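\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\NS}{{\mathbb{S}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\TT}{{\mathcal{T}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title{Parametric satellites and finiteness of Seifert surfaces in the four-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 57K10, 57K45.}

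\begin{abstract}
This article shows that a knot in $\NS^3$ bounds only finitely many Seifert surfaces of each genus up to topological isotopy in the four-ball relative to the boundary. It bounds at most one as soon as twice the genus exceeds the degree of the Alexander polynomial. The number is also finite in the smooth category if the boundary is allowed to move.

Inside $\NS^3$, infinite families of Seifert surfaces are produced by loops of satellite knots. We compute the monodromy of these loops on the equivariant intersection form of a pushed-in surface, and deduce that they never change its topological isotopy class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

A Seifert surface is far from being determined by its boundary and its genus. H. Schubert and K. Soltsien \cite{SS} proved that a knot which is not a satellite has finitely many Seifert surfaces of minimal genus up to isotopy. J. Eisner \cite{Eisner} found composite knots that have infinitely many.

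In 1982, C. Livingston \cite{Livingston} asked whether two Seifert surfaces of the same genus for the same knot always become isotopic once their interiors are pushed into $\D^4$. The answer came forty years later from K. Hayden, S. Kim, M. Miller, J. Park and I. Sundberg \cite{HKMPS}. They constructed pairs which are not even topologically isotopic in $\D^4$, and pairs which are topologically but not smoothly isotopic. They also gave infinite families of surfaces which are distinct only relative to the boundary. More topologically distinct pairs were found in \cite{AFMW}. In the opposite direction, A. Conway and M. Powell \cite{CP} showed that Livingston's question has a positive topological answer for knots with Alexander polynomial one.

These results raise the problem of how badly uniqueness can fail. \emph{Can a knot bound infinitely many Seifert surfaces of one genus that remain pairwise distinct in $\D^4$?} Surfaces in $\D^4$ that are not required to come from $\NS^3$ do occur in infinite families with a fixed boundary; see \cite{BV} for complex annuli and \cite{GHKP} for slice disks. There are also natural candidates among Seifert surfaces. One can twist a given surface along a satellite torus, and such a twist often acts with infinite order on the Alexander module. To our knowledge, no finiteness result valid for all knots was known.

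\subsection{Finiteness of Seifert surfaces in the four-ball}

Throughout, $K\subset\NS^3$ is an oriented knot and Seifert surfaces are connected and oriented. We write $\deg\Delta_K$ for the difference between the highest and the lowest exponent of the Alexander polynomial. Every Seifert surface of genus $g$ satisfies $2g\geq\deg\Delta_K$.

Our main result answers the question above in the negative in the topological category. It also does so in the smooth category when the boundary may move.

\begin{theorem}\label{thm:Main}
Let $K$ be a knot and let $g\geq0$. After being pushed into $\D^4$, the genus $g$ Seifert surfaces of $K$ form
\begin{itemize}
\item[(i)] finitely many classes under topological ambient isotopy relative to $\NS^3$;
\item[(ii)] at most one such class if $2g>\deg\Delta_K$;
\item[(iii)] finitely many classes under smooth ambient isotopies of $\D^4$ that are not required to fix the boundary.
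\end{itemize}
\end{theorem}

Part (ii) extends the result of Conway and Powell to all knots. Its hypothesis cannot be dropped, by the genus one examples of \cite{HKMPS}. Adding a trivial tube raises the genus, so (ii) has the following immediate consequence.

\begin{corollary}
Any two Seifert surfaces of the same genus for a knot become topologically isotopic in $\D^4$, relative to the boundary, after a single trivial tube is added to each.
\end{corollary}

We do not prove finiteness for the remaining equivalence relation, smooth isotopy relative to the boundary, and we claim nothing for links. Theorem \ref{thm:Main} does constrain that remaining case. An infinite family of genus $g$ Seifert surfaces for $K$, pairwise distinct under this relation, must contain an infinite subfamily whose members are topologically isotopic relative to the boundary and smoothly isotopic once the boundary moves.

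\subsection{Parametric satellites and their monodromy}

Our use of satellite loops is motivated by the work of E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas \cite{FMP}. They perform satellites and connected sums of Legendrian knots in families, and they compute the monodromy of the resulting loops one piece at a time. A small summand, their \emph{fly}, is carried along by the rest of the knot. Its generators have small action, so they are not affected by the motion \cite[Subsection 4.3]{FMP}. The corresponding loops of smooth knots appear in the work of A. Hatcher \cite{HatcherKnots} and R. Budney \cite{Budney}.

We use the loops obtained by rotating a pattern inside a neighborhood of its companion. Such a loop drags a Seifert surface $S$ to a new one $\tau(S)$, where $\tau$ is a Dehn twist along the satellite torus. We call $\tau$ a \textbf{satellite twist}.

\begin{theorem}\label{thm:Twist}
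For every Seifert surface $S$ and every satellite twist $\tau$, the surfaces $S$ and $\tau(S)$ are topologically isotopic in $\D^4$ relative to the boundary.
\end{theorem}

The invariant that we follow along the loop is the equivariant intersection form of the exterior of the pushed-in surface. The pattern resembles the fly, and the vanishing of certain linking numbers parallels the action argument of \cite{FMP}. In the critical case $2g=\deg\Delta_K$, with non-zero winding number, the form splits into a pattern part and a companion part. The monodromy fixes the first part and multiplies the second by a unit. The classification theorem of \cite{CP} then turns this isometry into an isotopy.

The case $2g>\deg\Delta_K$ is handled by an argument with lattices in the Alexander module. It follows the treatment of S-equivalence by J. Levine \cite{Levine} and H. Trotter \cite{Trotter}. We need to know that one stabilization is enough and to control the induced map on the Alexander module, so we give it in full. Part (iii) of Theorem \ref{thm:Main} uses only classical techniques.

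\section{Constructions in the space of knots}

In this Section we define satellite loops and describe their action on the Alexander module. We then show that they account for all infinite families of incompressible Seifert surfaces of a fixed genus.

We write $X$ for the exterior of $K$, and we identify a Seifert surface $S$ with $S\cap X$. Fix a collar $\NS^3\times[0,4]$ of $\partial\D^4=\NS^3\times\{0\}$. The \textbf{push-in} of $S$ is $(K\times[0,1])\cup(S\times\{1\})$, with its corner rounded. Surfaces that are isotopic in $X$ have push-ins that are smoothly isotopic relative to $\NS^3$.

Let $\Lambda=\Z[t^{\pm1}]$, let $\tilde X$ be the infinite cyclic cover of $X$, and let $A=H_1(\tilde X)$ be the Alexander module.

\subsection{Satellite loops}

Let $T$ be an incompressible torus in the interior of $X$, possibly parallel to $\partial X$. On one side it bounds a solid torus $V\cong\NS^1\times\D^2$ containing $K$. On the other side it bounds the exterior $E$ of a non-trivial knot, the \textbf{companion}. The \textbf{winding number} $w$ is the linking number of $K$ with a meridian of $V$.

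The group $\NS^1\times\NS^1$ acts on $V$ by rotations. Each class $\gamma\in H_1(T)$ determines a loop of rotations $R_\theta$, $\theta\in[0,1]$, whose orbits on $T$ represent $\gamma$.

\begin{definition}
The \textbf{satellite loop} of $(T,\gamma)$ is the loop of knots $R_\theta(K)$. Extend $R_\theta$ to an isotopy of $\NS^3$ by damping it across a collar of $T$ in $E$. The time one map $\tau$ is the \textbf{satellite twist} of $(T,\gamma)$.
\end{definition}

Thus $\tau$ is the Dehn twist along $T$ in the direction $\gamma$, and it is the identity outside the collar. Let $A_V,A_E\subset A$ be the images of the first homology groups of the preimages of $V\cap X$ and $E$ in $\tilde X$.

\begin{lemma}\label{lem:Lift}
We have $A=A_V+A_E$. The twist $\tau$ has a lift $\tilde\tau$ to $\tilde X$ which acts as the identity on $A_V$ and as $t^e$ on $A_E$, where $e=\pm\lk(\gamma,K)$. If $w=0$, then $\tilde\tau$ acts as the identity on $A$.
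\end{lemma}

\begin{proof}
The map $H_1(T)\to H_1(E)$ is onto, so each component of the preimage of $E$ has connected boundary. The first claim then follows from the Mayer--Vietoris sequence.

Take the lift which is the identity over $V\cap X$. Across the collar it interpolates between the identity and the deck transformation associated with $\pm\gamma$. Hence it equals that deck transformation over the rest of $E$. If $w=0$, every curve in $T$ has linking number zero with $K$, so $e=0$.
\end{proof}

\subsection{Seifert surfaces up to satellite twists}

The next statement is in the spirit of Haken's finiteness theorems; compare \cite{Wilson,JPW}. We include a proof, based on the following standard facts. A two-sided, possibly disconnected surface is called \textbf{essential} if it is incompressible and boundary-incompressible, and no component is a sphere, a disk or boundary-parallel.

\begin{itemize}
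\item[(a)] If $K$ is non-trivial, a finite family $\TT$ of disjoint incompressible tori cuts $X$ into pieces of two kinds. A \emph{simple} piece contains no essential annuli or tori. A \emph{Seifert} piece is a torus knot exterior, a cable space or a composing space, and it fibers over a planar orbifold of negative Euler characteristic. The fibers of two adjacent Seifert pieces are not isotopic in their common torus \cite{JS}.
\item[(b)] A simple piece contains finitely many isotopy classes of essential surfaces of any given Euler characteristic; see \cite{FO,JO} and \cite[Chapter 6]{Matveev}.
\item[(c)] An essential surface in a Seifert piece is isotopic to a vertical or a horizontal one \cite{HatcherNotes}. A horizontal surface consists of parallel fibers of a fibration over $\NS^1$ with connected fiber. This fiber is determined up to isotopy by its dual cohomology class \cite{Waldhausen}.
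\end{itemize}

\begin{proposition}\label{prop:Haken}
For every $g$, the incompressible genus $g$ Seifert surfaces of $K$ form finitely many classes under the equivalence relation generated by isotopy in $X$ and satellite twists.
\end{proposition}

\begin{proof}
The only incompressible Seifert surface of the unknot is the disk, so we assume that $K$ is non-trivial. Isotope $S$ so that it meets $\TT$ transversely in as few circles as possible. Then these circles are essential in $\TT$, and $S\cap M$ is essential in each piece $M$.

\textbf{Step 1: The number of circles is bounded.} Cut $S$ along $\TT$. Every component has non-empty boundary and $\chi\leq0$. An annular component lies in a Seifert piece. It is vertical, because horizontal surfaces have $\chi<0$. By (a), two annular components cannot share a circle.

Hence every circle lies in the boundary of a component with $\chi<0$. Such a component has at most $3|\chi|$ boundary circles, so $S\cap\TT$ has at most $3(2g-1)$ circles. It follows that the Euler characteristic and the number of components of each $S\cap M$ are bounded in terms of $g$.

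\textbf{Step 2: The pieces.} We claim that, as $S$ varies, there are finitely many possibilities for $S\cap M$ up to isotopy in $M$ and Dehn twists along incompressible tori inside $M$. In particular, finitely many slopes occur on each component of $\partial M$.

Every torus in $X$ separates, so the pieces form a tree. Each piece has one boundary torus facing $\partial X$, and we call the others \emph{inner}. We argue by induction, starting from the pieces farthest from $\partial X$. For a simple piece the claim is (b). Let $M$ be a Seifert piece.

Suppose that $S\cap M$ is vertical. It is then the preimage of a bounded number of disjoint arcs in the base. Regard the cone points as marked points. Such systems of arcs form finitely many orbits under the pure mapping class group of the base. This group is generated by Dehn twists, which lift to twists along incompressible vertical tori.

Suppose that $S\cap M$ is horizontal. It then consists of a bounded number of parallel copies of a connected surface $F$, which meets every inner torus. By the inductive hypothesis, the slopes of $F$ on the inner tori range over a finite set. Since the base is planar, these slopes and the Seifert fiber span $H_1(M;\Q)$. The class dual to $F$ is primitive and vanishes on these slopes, so they determine it up to sign. The claim now follows from (c).

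\textbf{Step 3: The collars.} Shrink the pieces so that they are separated by collars $T\times[0,1]$ in which $S$ is a product, and add such a collar of $\partial X$. Fix a longitude in $\partial X$ and a representative of each possibility in Step 2. After satellite twists and an isotopy, $S$ is bounded by this longitude and meets each piece in one of the representatives.

In each collar, $S$ is now the trace of an isotopy between two systems of $m$ parallel essential curves. Both systems belong to a finite list. The space of such systems with a given slope is homotopy equivalent to a circle. Its fundamental group is generated by the translation taking each curve to the next one. A twist along $T\times\{1/2\}$, in a direction which meets the slope once, changes the trace by $m$ times a generator. Up to isotopy and twists there are therefore at most $m$ possibilities in this collar, and the result follows.
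\end{proof}

\section{The marked form of a Seifert surface}

In this Section we encode the Seifert form of a surface together with its presentation of the Alexander module. We then explain why these data determine the topological isotopy class of the push-in.

Recall that $A$ has no $\Z$-torsion and that $t-1$ acts invertibly on it. We view $A$ inside $U=A\otimes\Q$, a vector space of dimension $\deg\Delta_K$. Put $\zeta=t(t-1)^{-1}$. Both $\zeta$ and $1-\zeta$ are automorphisms of $A$, and $t=\zeta(\zeta-1)^{-1}$.

Sesquilinear forms over $\Lambda$ are linear in the first variable and conjugate-linear in the second, where $\bar t=t^{-1}$. We write $H^*$ for the module of conjugate-linear functionals on a $\Lambda$-module $H$.

\subsection{Seifert lattices}

\begin{definition}
A \textbf{Seifert lattice} is a finitely generated free abelian group $L$ with a unimodular alternating form $\omega$ and an endomorphism $z$ such that
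\begin{equation}\label{eq:Adjoint}
\omega(za,b)+\omega(a,zb)=\omega(a,b).
\end{equation}
On $H=L\otimes\Lambda$ we extend $\omega$ sesquilinearly and put
\[
\beta=z+t(1-z),\qquad B(a,b)=\omega(\beta a,b).
\]
A \textbf{marking} is a homomorphism $q:L\to A$ whose $\Lambda$-linear extension $H\to A$ is onto with kernel $\beta H$.
\end{definition}

The determinant of $\beta$ is non-zero, since $\beta=\Id$ at $t=1$. Equation \eqref{eq:Adjoint} gives $B(b,a)=-t\,\overline{B(a,b)}$, so orthogonality for $B$ is a symmetric relation. The condition $q\beta=0$ is equivalent to $qz=\zeta q$.

Call $L$ \textbf{non-singular} if $\det z\neq0$.

\begin{lemma}\label{lem:Nonsingular}
A marked Seifert lattice is non-singular if and only if $\rank L=\dim U$. In that case $q$ is injective. Moreover, every element of $A$ is taken into $q(L)$ by some power of $\zeta(1-\zeta)$.
\end{lemma}

\begin{proof}
The subgroup $q(L)$ is $\zeta$-invariant and generates $A$ over $\Lambda$. Both $\zeta(1-\zeta)t$ and $\zeta(1-\zeta)t^{-1}$ are integer polynomials in $\zeta$, which gives the last claim. It also follows that $q(L)$ spans $U$, because its span is finite-dimensional and hence invariant under the inverse of $\zeta(1-\zeta)$.

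If $\det z=0$, then $q$ vanishes on $\ker z$, so $\rank L>\dim U$. If $\det z\neq0$, then $\det(1-z)\neq0$ by \eqref{eq:Adjoint}. Thus $\det\beta$ is a polynomial of degree $\rank L$ with non-zero constant term. Hence $\dim U=\rank L$, and $q$ is injective.
\end{proof}

\begin{definition}
A \textbf{marked form} is a free $\Lambda$-module $H$ of finite rank with a sesquilinear form $B$ and a surjection $\pi:H^*\to A$ whose kernel is $\{B(a,\cdot):a\in H\}$. An \textbf{isomorphism} of marked forms is an isometry $\Phi:H\to H'$ with $\pi\circ\Phi^*=\pi'$.
\end{definition}

A marked Seifert lattice $L$ defines a marked form $[L]$, with $\pi(\omega(c,\cdot))=q(c)$ for $c\in H$. We write $\HH$ for the unimodular form on $\Lambda^2$ with matrix
\[
\begin{pmatrix}0&1\\-t&0\end{pmatrix}.
\]
The orthogonal sum $[L]\oplus\HH$ is marked by extending $\pi$ by zero on the dual of $\HH$.

A marked Seifert lattice also defines a form on the dual space $U^*$, its \textbf{Milnor form}
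\[
\mu(\phi,\psi)=\omega^{-1}(\phi q,\psi q).
\]
Here $\omega^{-1}$ is the form on $\operatorname{Hom}(L,\Q)$ dual to $\omega$.

\subsection{The lattice of a Seifert surface}

Let $Y$ be the result of cutting $X$ along a Seifert surface $S$. For $a\in H_1(S)$, let $a^\pm\in H_1(Y)$ be its two push-offs. Put
\[
L_S=H_1(S),\qquad \omega(a,b)=\lk(a^+-a^-,b).
\]
Up to a universal sign, $\omega$ is the intersection form of $S$. By Alexander duality, $a\mapsto a^+-a^-$ is an isomorphism $L_S\to H_1(Y)$, and we use it to identify the two groups. Define $z$ by $\omega(za,b)=\lk(a^+,b)$. Then \eqref{eq:Adjoint} holds, $za$ corresponds to $a^+$, and $(z-1)a$ corresponds to $a^-$.

The cover $\tilde X$ is a chain of copies $t^kY$. We choose the generator $t$, independently of $S$, so that $a^+$ is glued to $ta^-$. Since $\beta a$ corresponds to $a^+-ta^-$, the Mayer--Vietoris sequence shows that $H_2(\tilde X)=0$ and that
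\begin{equation}\label{eq:Marking}
q(a)=[a^+]-[a^-]=(t-1)[a^-]
\end{equation}
is a marking of $L_S$. Choosing another lift of $Y$ multiplies $q$ by a power of $t$. This does not change the isomorphism class of $[L_S]$, since multiplication by $t$ is an isometry.

\begin{lemma}[Milnor \cite{Milnor}]\label{lem:Milnor}
The Milnor form of $L_S$ does not depend on $S$.
\end{lemma}

\begin{proof}
The boundary of $\tilde X$ is an open annulus whose core is null-homologous in $\tilde X$. Therefore $U^*=H^1(\tilde X;\Q)=H^1(\tilde X,\partial\tilde X;\Q)$. By \eqref{eq:Marking}, up to a universal sign, $\mu(\phi,\psi)$ is the cup product of $\phi\circ(t-1)$ and $\psi\circ(t-1)$ evaluated on a lift of $S$. Since $H_2(\tilde X)=0$, the class of this lift in $H_2(\tilde X,\partial\tilde X)$ is determined by its boundary. That boundary does not depend on $S$.
\end{proof}

\subsection{From marked forms to isotopies}

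Let $F\subset\D^4$ be a connected, oriented, locally flat surface with boundary $K$, and suppose that its exterior $W$ has fundamental group $\Z$. The module $A$ is then a direct summand of $H_1(\partial W;\Lambda)$. Poincar\'e duality identifies $H_2(W,\partial W;\Lambda)$ with $H_2(W;\Lambda)^*$.

Let $\Phi$ be an isometry between the $\Lambda$-valued intersection forms of two such exteriors. The map $(\Phi^*)^{-1}$ induces an isomorphism between the groups $H_1(\partial W;\Lambda)$. This isomorphism restricts to an automorphism $h_\Phi$ of $A$. We use the following case of \cite[Theorem 1.3]{CP}, in which the homeomorphism of the knot exterior is the identity; the isotopy comes from the Alexander trick.

\begin{theorem}[Conway--Powell \cite{CP}]\label{thm:CP}
Let $F_0$ and $F_1$ be two such surfaces of the same genus. Suppose that there is an isometry $\Phi$ between the intersection forms of their exteriors with $h_\Phi=\Id$. Then $F_0$ and $F_1$ are topologically ambient isotopic relative to $\NS^3$.
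\end{theorem}

\begin{proposition}\label{prop:Criterion}
If $[L_S]\cong[L_{S'}]$, then the push-ins of $S$ and $S'$ are topologically ambient isotopic relative to $\NS^3$.
\end{proposition}

\begin{proof}
The computation of the intersection form is standard, see for instance \cite{COT}, but we need to follow the marking as well. Let $W$ be the exterior of the push-in of $S$. Cutting $W$ along the trace $S\times[0,1]$ of the push gives a four-ball $D$. The manifold $Y$ sits in $\partial D$ as it does in $\NS^3$. Thus $\pi_1(W)=\Z$, and the universal cover of $W$ is a chain of balls $t^kD$.

For a cycle $c$ in $\partial D$, let $C(c)$ be a chain in $D$ with boundary $c$. By Mayer--Vietoris, $a\mapsto C(a^+)-tC(a^-)$ identifies $H=L_S\otimes\Lambda$ with $H_2(W;\Lambda)$. Likewise,
\[
H_2(W,X;\Lambda)=H_2(D,Y)\otimes\Lambda=H_1(Y)\otimes\Lambda=H.
\]
The exact sequence of the pair $(W,X)$ becomes
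\[
0\longrightarrow H\stackrel{\beta}{\longrightarrow}H\stackrel{q}{\longrightarrow}A\longrightarrow0.
\]
Intersection numbers of chains in $D$ are linking numbers of their boundaries. Hence, up to a sign which is independent of $S$, the intersection form is given on $a,b\in L_S$ by
\[
\lambda(a,b)=(1-t^{-1})\lk(a^+,b)+(1-t)\lk(a^-,b)=(1-t^{-1})B(a,b).
\]

Now consider the map $H=H_2(W,X;\Lambda)\to H_2(W,\partial W;\Lambda)=H^*$. It sends $\beta a$ to $\lambda(a,\cdot)=(1-t^{-1})\omega(\beta a,\cdot)$. Since $\det\beta\neq0$, it sends every $c\in H$ to $(1-t^{-1})\omega(c,\cdot)$. It follows that the boundary map $H^*\to H_1(\partial W;\Lambda)$ takes $(1-t^{-1})\phi$ to $\pi(\phi)\in A$, for every $\phi\in H^*$.

An isomorphism of marked forms is therefore an isometry $\Phi$ of intersection forms with $h_\Phi=\Id$. The two surfaces have the same genus because the ranks agree, so Theorem \ref{thm:CP} applies.
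\end{proof}

\section{Parametric satellites and the marked form}

In the first part of the Section we show that a singular lattice retains no information beyond its rank and its Milnor form. We then compute the monodromy of a satellite loop on a non-singular lattice and prove Theorem \ref{thm:Twist}.

\subsection{Reductions}

Let $y$ be a primitive vector of a Seifert lattice $L$ with $zy=\epsilon y$, where $\epsilon\in\{0,1\}$. By \eqref{eq:Adjoint}, its $\omega$-orthogonal $y^\perp$ is $z$-invariant. Thus $\bar L=y^\perp/\Z y$ is a Seifert lattice, which we call the \textbf{reduction} of $L$ along $y$. Every singular lattice has a reduction.

\begin{lemma}\label{lem:Reduction}
The inclusion $y^\perp\subset L$ induces an isomorphism $\coker\bar\beta\to\coker\beta$. In particular, markings of $L$ restrict to markings of $\bar L$. For any marking, $[L]\cong[\bar L]\oplus\HH$, and $L$ and $\bar L$ have the same Milnor form.
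\end{lemma}

\begin{proof}
Choose $x\in L$ with $\omega(x,y)=1$, and identify $\bar L$ with the $\omega$-orthogonal $L_0$ of $x$ and $y$. We have $\beta y=t^{1-\epsilon}y$, so $y$ vanishes in $\coker\beta$. For every $b\in H$,
\[
B(y,b)=t^{1-\epsilon}\omega(y,b),\qquad B(b,y)=t^{\epsilon}\omega(b,y).
\]
Also $B(x,x)=(1-t)\omega(zx,x)$. Adding $y$ to $x$ changes $B(x,x)$ by $\pm(1-t)$ and does not change $L_0$. We may thus assume that $B(x,x)=0$. The $\Lambda$-span $P$ of $x$ and $y$ then has matrix $\HH$ in the basis $t^{-\epsilon}x$, $y$.

For $l\in L_0\otimes\Lambda$ there is a unique $c(l)\in\Lambda$ with $B(l+c(l)y,x)=0$. The vectors $l+c(l)y$ form the $B$-orthogonal complement $P'$ of $P$, and $H=P'\oplus P$. The map $l\mapsto l+c(l)y$ is an isometry from the form of $\bar L$ to $P'$.

The functional $\omega(l,\cdot)$ vanishes on $P$. On $P'$ it restricts to the functional defined by $l$ in $\bar L$. As $P$ is unimodular, this gives both the isomorphism of cokernels and the isomorphism of marked forms.

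Finally, $\omega$ splits orthogonally over $L_0\oplus\langle x,y\rangle$. The second summand does not contribute to the Milnor form, because $q(y)=0$.
\end{proof}

\subsection{Changing the lattice}

\begin{proposition}\label{prop:OneStabilization}
If $L$ and $L'$ are non-singular marked Seifert lattices with the same Milnor form, then $[L]\oplus\HH\cong[L']\oplus\HH$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:Nonsingular}, we can identify $L$ and $L'$ with $\zeta$-invariant subgroups of $A$ of full rank, on which $z$ acts as $\zeta$. Since the Milnor forms agree, both are unimodular for the same alternating form $\omega$ on $U$. We argue by induction on the index of $L\cap L'$ in $L'$. If the index is one, then $L'\subset L$, and unimodularity gives $L=L'$.

Otherwise, $L'/(L\cap L')$ is a non-zero finite $\Z[\zeta]$-module. By Lemma \ref{lem:Nonsingular}, $\zeta(1-\zeta)$ is nilpotent on it. A minimal non-zero submodule is therefore cyclic of prime order $p$, and $\zeta$ acts on it as some $\epsilon\in\{0,1\}$. So there is $v\in L'\setminus L$ with
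\[
f:=pv\in L,\qquad u:=(\zeta-\epsilon)v\in L\cap L'.
\]

Let $\hat L=L\oplus\Z x\oplus\Z y$, where $x$ and $y$ are $\omega$-orthogonal to $L$ and $\omega(x,y)=1$. For $l\in L$, define
\[
\hat zl=\zeta l-\omega(u,l)y,\qquad
\hat zx=\epsilon x+u-\omega(u,v)y,\qquad
\hat zy=(1-\epsilon)y.
\]
The coefficient $\omega(u,v)$ is an integer because $u,v\in L'$. Equation \eqref{eq:Adjoint} is checked directly on the pairs $(l,l')$, $(x,l)$, $(y,l)$ and $(x,y)$. Thus $\hat L$ is a Seifert lattice, and its reduction along $y$ is $L$.

Put $\hat q(l)=l$, $\hat q(x)=v$ and $\hat q(y)=0$. Then $\hat q\hat z=\zeta\hat q$, so $\hat q$ descends to $\coker\hat\beta$. By the first claim of Lemma \ref{lem:Reduction}, $\hat q$ is a marking.

The lattice $\hat L$ has a second reduction. The vector $y'=px-f$ is primitive, since $f\notin pL$. It satisfies
\[
\hat zy'=\epsilon px+pu-p\,\omega(u,v)y-(\epsilon f+pu)+\omega(u,f)y=\epsilon y'.
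\]
Let $L''$ be the reduction along $y'$. It has rank $\dim U$, so it is non-singular. By Lemma \ref{lem:Reduction}, it has the same Milnor form as $L$, and
\[
[L]\oplus\HH\cong[\hat L]\cong[L'']\oplus\HH.
\]

As a subgroup of $A$, the lattice $L''$ is $\hat q((y')^\perp)$. The orthogonal $(y')^\perp$ contains $x$. It also contains $l+\omega(v,l)y$ for every $l\in L\cap L'$. Hence $L''$ contains both $v$ and $L\cap L'$. The index of $L''\cap L'$ in $L'$ is thus smaller than that of $L\cap L'$, and the inductive hypothesis concludes the proof.
\end{proof}

\begin{corollary}\label{cor:Singular}
If $S$ and $S'$ are Seifert surfaces of genus $g$ for $K$ and $2g>\deg\Delta_K$, then $[L_S]\cong[L_{S'}]$.
\end{corollary}

\begin{proof}
Put $k=g-\frac12\deg\Delta_K\geq1$. After $k$ reductions, $L_S$ and $L_{S'}$ become non-singular lattices $L$ and $L'$. By Lemma \ref{lem:Reduction},
\[
[L_S]\cong[L]\oplus\HH^{k},\qquad [L_{S'}]\cong[L']\oplus\HH^{k}.
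\]
By Lemmas \ref{lem:Milnor} and \ref{lem:Reduction}, $L$ and $L'$ have the same Milnor form. Since $k\geq1$, Proposition \ref{prop:OneStabilization} applies.
\end{proof}

\subsection{The monodromy of a satellite loop}

We return to a satellite torus $T$, with sides $V$ and $E$. A general Seifert surface can meet $T$ in many circles, with both orientations. The following Lemma shows that, in the non-singular case, the pattern is nevertheless algebraically isolated from the companion. It is our counterpart to the triviality of the monodromy of a fly in \cite{FMP}.

\begin{lemma}\label{lem:Splitting}
Suppose that $w\neq0$, and let $S$ be a Seifert surface transverse to $T$ with $2g=\deg\Delta_K$. Let $L_V$ and $L_E$ be the images in $L_S$ of $H_1(S\cap V)$ and $H_1(S\cap E)$. Then $L_S=L_V\oplus L_E$, and this splitting is $\omega$-orthogonal and $z$-invariant. Moreover, $q(L_V)\subset A_V$ and $q(L_E)\subset A_E$.
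\end{lemma}

\begin{proof}
The group $H_1(E)\cong\Z$ is generated by a meridian of $V$, which links $K$ exactly $w\neq0$ times. So a curve in $E$ is null-homologous in $E$ if and only if it has linking number zero with $K$. Every curve in the interior of $S$ has linking number zero with $K$.

Let $r$ be a circle of $S\cap T$. By the above, $r$ either bounds a disk in $T$ or is a longitude, which bounds a Seifert surface of the companion in $E$. All curves on such a surface are null-homologous in $E$, so the surface lifts to $\tilde X$. In both cases the lifts of $r$ bound in $\tilde X$, and $q(r)=0$ by \eqref{eq:Marking}. The marking is injective by Lemma \ref{lem:Nonsingular}. Hence $r$ is null-homologous in $S$, and so it separates $S$.

The graph dual to the circles of $S\cap T$ in $S$ is therefore a tree, and $L_S=L_V+L_E$. A class $a\in L_E$ is represented by curves which bound in $E$. Thus $\lk(a^\pm,b)=0$ for every $b\in L_V$; that is,
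\[
\omega(a,b)=\omega(za,b)=0.
\]
Since $\omega$ is unimodular, the sum is direct and each summand is the $\omega$-orthogonal of the other. Together with \eqref{eq:Adjoint}, the last display shows that $z$ preserves both summands. The final claim follows from \eqref{eq:Marking}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Twist}]
By Proposition \ref{prop:Criterion}, it suffices to show that $[L_{\tau(S)}]\cong[L_S]$. If $2g>\deg\Delta_K$, this is Corollary \ref{cor:Singular}. So assume that $2g=\deg\Delta_K$.

The twist $\tau$ is an orientation-preserving diffeomorphism of $\NS^3$. It thus identifies the Seifert lattices $L_S$ and $L_{\tau(S)}$, and under this identification the marking of $L_{\tau(S)}$ is $\tilde\tau_*q$. We need an isometry $\Phi$ of $(H,B)$ such that
\begin{equation}\label{eq:Goal}
\pi\circ(\Phi^*)^{-1}=\tilde\tau_*\circ\pi.
\end{equation}
If $w=0$, then $\tilde\tau_*=\Id$ by Lemma \ref{lem:Lift}, and we take $\Phi=\Id$.

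If $w\neq0$, make $S$ transverse to $T$ and apply Lemma \ref{lem:Splitting}. With $e$ as in Lemma \ref{lem:Lift}, put
\[
\Phi=\Id\oplus\, t^e\quad\text{on}\quad H=(L_V\otimes\Lambda)\oplus(L_E\otimes\Lambda).
\]
This map preserves $\omega$ and commutes with $\beta$, so it is an isometry of $B$. The map $(\Phi^*)^{-1}$ sends $\omega(c,\cdot)$ to $\omega(\Phi c,\cdot)$. By Lemmas \ref{lem:Lift} and \ref{lem:Splitting}, we have $q\Phi=\tilde\tau_*q$. This is \eqref{eq:Goal}.
\end{proof}

\begin{example}
The marked lattice itself does remember the twist. Let $K$ be the connected sum of two copies of the knot $5_2$, and let $S$ be a boundary connected sum of two genus one surfaces. Let $T$ swallow one summand and follow the other, and let $\gamma$ be a meridian of $V$. For $\tau^n(S)$, the image of the marking is
\[
q(L_V)\oplus t^{\pm n}q(L_E).
\]
An isotopy in $X$ changes this subgroup only by an overall power of $t$. The roots of $2t^2-3t+2$ are not algebraic integers, so no non-zero power of $t$ preserves either summand. The surfaces $\tau^n(S)$ are thus pairwise non-isotopic in $X$, as in \cite{Eisner}, while their marked forms are all isomorphic.
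\end{example}

\section{Finiteness of Seifert surfaces in the four-ball}

In this Section we put the previous results together to prove Theorem \ref{thm:Main}.

\subsection{Topological isotopy relative to the boundary}

\begin{proof}[Proof of Theorem \ref{thm:Main}, parts (i) and (ii)]
Part (ii) follows from Corollary \ref{cor:Singular} and Proposition \ref{prop:Criterion}.

For part (i), only the case $2g=\deg\Delta_K$ remains. Seifert surfaces of this genus have minimal genus, so they are incompressible. By Proposition \ref{prop:Haken}, they form finitely many classes up to isotopy in $X$ and satellite twists. Isotopies in $X$ do not change the class of the push-in, and by Theorem \ref{thm:Twist} neither do satellite twists.
\end{proof}

\subsection{Smooth isotopy with moving boundary}

Compressible surfaces are handled by the following standard observation.

\begin{lemma}\label{lem:Tubes}
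The push-in of any Seifert surface is smoothly isotopic, relative to the boundary, to the connected sum of the push-in of an incompressible Seifert surface with an unknotted closed orientable surface.
\end{lemma}

\begin{proof}
We use two facts from \cite{Boyle,HK}. An orientation-compatible $1$-handle attached to a surface in dimension four is determined, up to isotopy, by the homotopy class of its core. A closed surface contained in a standard $3$-sphere is unknotted.

By induction on the genus, it is enough to treat one compression. Suppose first that $S$ compresses to a connected surface $S_1$. Then the push-in of $S$ is obtained from that of $S_1$ by attaching a $1$-handle. The group of the exterior is generated by a meridian, so all possible cores are homotopic. The handle is therefore trivial.

Suppose now that $S$ compresses to $S_1\sqcup\Sigma$, with $\Sigma$ closed. Then $S$ is obtained by tubing along an arc in $\NS^3$ whose interior misses both surfaces. In the push-in, move $\Sigma$ to the level $\NS^3\times\{3\}$ and the arc to the level $\NS^3\times\{2\}$, dragging the two ends of the arc vertically. The level $\NS^3\times\{2\}$ separates the two surfaces. This exhibits the push-in of $S$ as the connected sum of the push-in of $S_1$ with the unknotted surface $\Sigma$.
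\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}, part (iii)]
A satellite twist $\tau$ is the time one map of an isotopy of $\NS^3$. Extend this isotopy to $\D^4$ so that it acts levelwise on $\NS^3\times[0,2]$. It carries the push-in of $S$ to that of $\tau(S)$, while the boundary runs through the satellite loop.

By Proposition \ref{prop:Haken}, the push-ins of the incompressible Seifert surfaces of genus at most $g$ thus form finitely many smooth ambient isotopy classes. By Lemma \ref{lem:Tubes}, each of these classes gives rise to one class of genus $g$, and every push-in of genus $g$ arises in this way.
\end{proof}

\begin{remark}
The same argument isolates what is missing for smooth isotopy relative to the boundary. Finiteness holds for $K$ in every genus if and only if, for each incompressible Seifert surface, its images under products of satellite twists have finitely many push-ins up to that relation. By Theorem \ref{thm:Twist}, no topological invariant can tell these push-ins apart.
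\end{remark}

\end{document}
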